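# The Rudnick–du Sautoy dichotomy for Euler products in $p$ and $p^{-s}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Rudnick and du Sautoy that an Euler product $\prod_p W(p,p^{-s})$, with $W$ an integer polynomial, continues meromorphically to $\mathbb C$ only if it is a finite product of integer powers of functions $\zeta(bs-a)$. The proof is unconditional, covers rational functions $W$ and all number fields, and determines the largest half-plane of meromorphy. We also prove that the edge of this half-plane is a natural boundary in three broad cases. One of them includes products with no zeros or poles accumulating at the edge, where Estermann's method cannot apply. As an application we answer a question of Carnevale, Shechter and Voll on representation zeta functions of nilpotent groups.

## 1. Introduction

Let $K$ be a number field. Throughout, $\mathfrak p$ is a nonzero prime of $\mathcal O_K$ and $q$ is its norm. Let $W=P_1/P_2$ with coprime $P_1,P_2\in 1+Y\mathbb Z[X,Y]$, and put
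$$Z(s)=\prod_{\mathfrak p}W(q,q^{-s}).$$
Many zeta functions of groups and rings have this form. Carnevale, Shechter and Voll [CSV] computed one such family by enumerating traceless $n\times n$ matrices. For $n\le3$ their zeta functions factor into Dedekind zeta functions. For $n\ge 4$ they found no such factorization and asked whether there is a natural boundary. We address the general problem behind this question.

There is a unique formal expansion
$$W=\prod_{a\ge0,\ b\ge1}(1-X^aY^b)^{c_{a,b}},\qquad c_{a,b}\in\mathbb Z. \tag{1.1}$$
Call $W$ *cyclotomic* if this product is finite. Then $Z(s)=\prod\zeta_K(bs-a)^{-c_{a,b}}$ is meromorphic on $\mathbb C$. The irreducible factors of $1-X^aY^b$, normalized to have constant term $1$, are cyclotomic.

Cyclotomic factors do not affect meromorphic continuation. We may therefore assume that $W$ is *reduced*: $W\neq1$ and no irreducible factor of $P_1P_2$ is cyclotomic. Put
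$$\beta=\max\{a/b:\ b\ge1,\ X^aY^b\text{ occurs in }P_1\text{ or }P_2\}.$$

**Conjecture** (Rudnick, du Sautoy; see [dSG, 1.4], [dSW, 1.11] and, for the two-part form, [BS2]). *Let $K=\mathbb Q$ and let $W$ be a polynomial.*

*(a) $Z$ continues meromorphically to $\mathbb C$ if and only if $W$ is cyclotomic.*

*(b) If $W$ is reduced, then $\Re s=\beta$ is a natural boundary of $Z$.*

### Results

We prove (a) in a stronger form.

**Theorem A.** *Let $K$ be any number field and $W$ any reduced rational function as above. Then $Z$ is meromorphic in $\Re s>\beta$ and has no meromorphic continuation to any neighbourhood of $s=\beta$. Consequently, for arbitrary $W$, the product $Z$ continues meromorphically to $\mathbb C$ if and only if $W$ is cyclotomic.*

The conclusion is unaffected if finitely many Euler factors are replaced by other nonzero rational functions of $q^{-s}$. So it applies to every uniform zeta function of a group or ring.

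For (b) we need some invariants of a reduced $W$. By Puiseux's theorem there is an integer $N\ge1$ with $N\beta\in\mathbb Z$ such that, for large $q$,
$$W(q,q^{-\beta}u)=\prod_j(1-\alpha_j(x_q)u)^{\varepsilon_j},\qquad x_q=q^{-1/N}. \tag{1.2}$$
Here the $\alpha_j$ are finitely many distinct nonzero convergent power series, and $\varepsilon_j\in\mathbb Z\setminus\{0\}$. Put $\omega_j=\alpha_j(0)$ and $J=\{j:\omega_j\ne0\}$. The definition of $\beta$ gives $J\neq\varnothing$.

* The *ghost* of $W$ is $\prod_j(1-\omega_ju)^{\varepsilon_j}\in\mathbb Q(u)$. For a polynomial $W$ it consists of the terms with $a=\beta b$.
* $W$ is *expanding* if, for some $j$, $|\alpha_j(x)|>1$ for all small $x>0$. Equivalently, almost all Euler factors have zeros or poles in $\Re s>\beta$.
* $\theta$ is the least number that equals $\beta b-a$ for infinitely many $(a,b)$ with $c_{a,b}\ne0$ (and $\theta=\infty$ if there is none).
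* For $j\in J$ let $N\kappa_j$ be the order of vanishing of $\alpha_j(x)-\omega_j$ at $0$. Put $\kappa=\min_{j\in J}\kappa_j$.

**Theorem B.** *Let $W$ be reduced. The line $\Re s=\beta$ is a natural boundary for the meromorphic continuation of $Z$ in each of the following cases:*

*(i) $W$ is expanding;*

*(ii) $\theta<1/2$;*

*(iii) $K=\mathbb Q$, $W$ is a polynomial, and $\kappa\ge1$.*

**Corollary C.** *Let $K=\mathbb Q$ and let $W$ be a reduced polynomial with squarefree ghost. Then (b) holds, except possibly when $W$ is non-expanding and $1/2\le\theta<1$. In particular it holds whenever $\beta\in\mathbb Z$.*

For example, $\prod_p(1-p^{2-s}+p^{-s})$ has natural boundary $\Re s=2$, and $\sum_n\mu(n)\varphi(n)n^{-s}$ has natural boundary $\Re s=1$.

**Corollary D.** *For $n\ge4$ and every ring of integers $\mathcal O$, the representation zeta function of the nilpotent group $K_n(\mathcal O)$ of [CSV] has natural boundary $\Re s=2n-3$.*

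We do not prove (b) in full. For instance, it remains open for $W=1+Y+XY^2$, which is non-expanding with $\theta=\kappa=1/2$.

### Previous work

Estermann [E] and Dahlquist [Da] settled the case where $W$ does not involve $X$. Analogues in several complex variables are in [BEL] and [De]. Du Sautoy, Grunewald and Woodward [dSG], [dSW, Ch. 5] obtained the continuation to $\Re s>\beta$ and natural boundaries for several classes of polynomials, including those with non-cyclotomic ghost.

The most complete classification, for $K=\mathbb Q$, is due to Bhowmik and Schlage-Puchta [BS2, Theorem 1]. In our notation it gives:

* a natural boundary if the ghost is not cyclotomic, or if $W$ is expanding and $\theta\ge1$;
* a singularity at $\beta$ if $\theta<1$.

In [BS1, Theorem 2] they treat non-expanding $W$ with $\theta<1/2$, provided that the relevant $c_{a,b}$ are nonzero for many *prime* values of $b$.

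These arguments all produce zeros or poles accumulating at the line. As [BS2] shows, in the remaining case there are none, so no refinement of Estermann's method can prove the conjecture. The survey [Bh] singles out $\prod_p(1-p^{2-s}+p^{-s})$ as an example where not even a singularity at $s=2$ could be shown. See [BV] for a recent account.

Theorem A closes this remaining case of (a), and Theorem B(iii) gives natural boundaries within it. Both use new methods.

* For Theorem A we study a Mellin transform of $Z'/Z$ at $\beta$. It detects the poles of $\sum_{\mathfrak p}q^{-w}\log q$ at $w=1/\ell$, for large primes $\ell$.
* For B(iii) we test $Z'/Z$ against a rapidly oscillating function that resonates with the Euler factors because primes are integers.

Parts (i) and (ii) of Theorem B remove the side conditions above and hold over all number fields. Their proof adapts a counting idea from [BS1, Lemma 1]. None of the earlier natural boundary results is assumed.

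## 2. Preliminaries

From now on $W$ is reduced. We regard $Z$ as a function of $z=s-\beta$, which frees the letter $s$. Write $W_{\mathfrak p}(z)=W(q,q^{-\beta-z})$.

Let $\nu(w)$ be the order of $\zeta_K$ at $w$. We use the following standard facts [IK, Prop. 5.7]. There are $O(\log(|t|+2))$ nontrivial zeros $\rho$ with $|\Im\rho-t|\le1$, counted with multiplicity. For $\Re w\geq 0$ bounded and $|\Im w|\ge2$,
$$\frac{\zeta_K'}{\zeta_K}(w)=\sum_{|\Im(\rho-w)|\le1}\frac{\nu(\rho)}{w-\rho}+O(\log|\Im w|). \tag{2.1}$$

For a cut-off $q_0$ put $D(w)=\sum_{q>q_0}q^{-w}\log q$, the sum being over prime ideals. Then $D(w)\ll q_0^{-\Re w}$ for $\Re w\ge2$. Up to an entire function, $D(w)$ equals $-\sum_m\mu(m)(\zeta_K'/\zeta_K)(mw)$. Hence $D$ is meromorphic in $\Re w>0$, and its poles are simple, with residues
$$r(w)=-\sum_{m\ge1}\frac{\mu(m)}m\,\nu(mw). \tag{2.2}$$

**Lemma 1.** *Fix a real $a\ge1$. For all sufficiently large primes $\ell$, the point $a/\ell$ is a pole of $D$ if and only if $a=1$.*

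*Proof.* A nonzero term in (2.2) at $w=a/\ell$ requires $m/\ell=\rho/a$, where $\rho$ is one of the finitely many points of $(0,1]$ with $\nu(\rho)\ne0$. If $\rho/a<1$, then $m/\ell$ is in lowest terms, so $\rho$ determines $\ell$. For large $\ell$ the only possibility is thus $\rho=a=1$ and $m=\ell$. It gives $r(1/\ell)=-1/\ell$. ∎

Write $\sum_j\varepsilon_j\alpha_j(x)^k=\sum_{n\ge0}a_n(k)x^n$. In the variables $x,u$, expansion (1.1) reads $\prod_{n\ge0,k\ge1}(1-x^nu^k)^{c_n(k)}$, where $k=b$ and $n/N=\beta b-a$. Taking logarithms and applying Möbius inversion gives
$$c_n(k)=\frac1k\sum_{m\mid(n,k)}\mu(m)\,a_{n/m}(k/m). \tag{2.3}$$

**Lemma 2.** *$Z$ is meromorphic in $\Re z>0$, and there*
$$\operatorname{ord}_zZ=\operatorname{loc}(z)-\sum_{n=0}^{N-1}\sum_{k\ge1}c_n(k)\,\nu(n/N+kz),\qquad \operatorname{loc}(z):=\sum_{\mathfrak p}\operatorname{ord}_zW_{\mathfrak p}. \tag{2.4}$$

*Proof.* Cauchy's estimate gives $a_n(k)\ll C^{n+k}$ for some $C$. For large $q_0$ and large $\Re z$, (1.2) gives
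$$\frac{Z'}{Z}(z)=\sum_{q\le q_0}\frac{W_{\mathfrak p}'}{W_{\mathfrak p}}(z)+\sum_{n\ge0,\ k\ge1}a_n(k)D(n/N+kz).$$
Given $\sigma>0$, take $q_0$ so large that the last series, minus finitely many terms, converges normally in $\Re z>\sigma$, and that the $W_{\mathfrak p}$ with $q>q_0$ have no zeros or poles there. Then $Z'/Z$ has only simple poles in this half-plane. By (2.2) and (2.3) the residues are the integers in (2.4). Terms with $n\ge N$ vanish because $\nu=0$ on $\Re w>1$. ∎

Suppose that all $|\omega_j|\le1$. The $\omega_j$ are the roots of a monic integer polynomial. By Kronecker's theorem there is an $M$ with $\omega_j^M=1$ for all $j\in J$. Hence the ghost is a finite product of factors $(1-u^k)^{\pm1}$. For $j\in J$ write
$$\alpha_j(x)=\omega_je^{-\delta_j(x)},\qquad \delta_j(x)=\gamma_jx^{N\kappa_j}(1+O(x)),\quad\gamma_j\ne0. \tag{2.5}$$
Here $\delta_j\not\equiv0$: otherwise $P_1P_2$ would share a factor with $1-X^{\beta MN}Y^{MN}$, and $W$ would not be reduced.

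Now suppose that $W$ is non-expanding. Since $|\alpha_j(x)|^2$ is real analytic, all $|\alpha_j(x)|\le1$ for small $x\ge0$, and the last paragraph applies. Fix $\varrho>0$ so small that:

* $\Re\delta_j(x)\ge0$ for $0\le x\le\varrho$ and $j\in J$;
* on $|x|\le\varrho$ all our series converge, $|\delta_j|\le\pi/M$, and the $O(x)$ in (2.5) has modulus at most $1/2$;
* $|\alpha_j|\le1$ on $|x|\le\varrho$ for $j\notin J$.

Fix a large $q_0$ with $q_0^{-1/(2N)}\le\varrho/2$, and define
$$B_k(x)=\sum_{j\in J}\varepsilon_j\omega_j^k\big(e^{-k\delta_j(x)}-1\big),\qquad F(z)=\sum_{q>q_0}\log q\sum_{k\ge1}B_k(x_q)q^{-kz}. \tag{2.6}$$

**Lemma 3.** *If $W$ is non-expanding, then $Z'/Z-F$ continues meromorphically to $\Re z>-1/(2N)$.*

*Proof.* The difference has three parts. The first comes from the finitely many $W_{\mathfrak p}$ with $q\le q_0$. The second comes from the Euler product of the ghost, which is meromorphic on $\mathbb C$.

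The third comes from the $j\notin J$. For these $\alpha_j^k=O(x^k)$, so this part has the form $\sum_{1\le k\le n}a'_n(k)D(n/N+kz)$ with $a_n'(k)\ll\varrho^{-n}$. In the stated half-plane $\Re(n/N+kz)>n/(2N)$. So the series converges normally after finitely many meromorphic terms are removed. ∎

## 3. Proof of Theorem A

For expanding $W$, Theorem A follows from Lemma 2 and Theorem B(i), which is proved independently in §4. So let $W$ be non-expanding, and suppose that $Z$ is meromorphic near $z=0$. By Lemma 3, so is $F$. We derive a contradiction.

### 3.1. A Mellin transform

For small $\eta>0$ put
$$\mathcal Hf(s)=\frac1{\Gamma(s+1)\Gamma(-s)}\int_0^{e^{i\eta}\infty}f(t)\,t^s\,dt\qquad(\Re s\text{ large}).$$
Here $f$ is meromorphic near $0$, and is holomorphic and exponentially decaying along the open ray of integration.

Let $C_\rho$ be the Hankel contour that comes in along this ray, traverses $|t|=\rho$ counterclockwise, and returns. On it $\arg(-t)$ increases from $\eta-\pi$ to $\eta+\pi$. Since $\Gamma(s+1)\Gamma(-s)=-\pi/\sin\pi s$, for small $\rho$ we have
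$$\mathcal Hf(s)=-\frac1{2\pi i}\int_{C_\rho}f(t)(-t)^s\,dt. \tag{3.1}$$
Thus $\mathcal Hf$ is entire, and it is $O(\rho^s)$ for real $s\le0$.

Put $\Pi(w,s)=\mathcal H[D(w+\cdot)](s)$ whenever $\Re w>0$ and $D$ has no pole on $w+e^{i\eta}\mathbb R_{>0}$. Termwise integration gives
$$\Gamma(-s)\,\Pi(w,s)=\sum_{q>q_0}q^{-w}(\log q)^{-s}\qquad(\Re w>1). \tag{3.2}$$
Enlarging the circle in (3.1) gives
$$\Pi(w,s)=\sum_{0<|w-w'|<\rho}r(w')(w-w')^s-\frac1{2\pi i}\int_{C_\rho}D(w+t)(-t)^s\,dt \tag{3.3}$$
for any $\rho<\Re w$ such that the circle meets no pole.

We now compute $\mathcal HF$. Fix an integer $n_1>2N$. Choose $\eta$ so that no ray $n/N+e^{i\eta}\mathbb R_{>0}$ with $n\ge1$ meets a pole of $D$.

Since $\Re\delta_j\ge0$, the $n$th derivative of $B_k$ is $O_n(k^n)$ on $[0,\varrho]$. On this interval Taylor's theorem gives
$$B_k(x)=\sum_{1\le n<n_1}b_n(k)x^n+R_k(x),\qquad b_n(k)\ll k^n,\quad R_k(x)\ll(kx)^{n_1}. \tag{3.4}$$
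Hence, throughout $\Re z>0$,
$$F(z)=\sum_{1\le n<n_1}\sum_kb_n(k)D(n/N+kz)+\sum_{q>q_0}\log q\sum_kR_k(x_q)q^{-kz}.$$
For $\Re s>n_1$, absolute convergence allows termwise integration:
$$\mathcal HF(s)=\sum_{1\le n<n_1}\Pi(n/N,s)\sum_k\frac{b_n(k)}{k^{s+1}}+\frac1{\Gamma(-s)}\sum_{q>q_0}(\log q)^{-s}\sum_k\frac{R_k(x_q)}{k^{s+1}}. \tag{3.5}$$

For $\omega^M=1$, $|\delta|<2\pi/M$ and $\Re s<-1$, put
$$T_\omega(\delta,s)=\sum_{\lambda\in\mathbb R\setminus\{0\},\ e^{i\lambda}=\omega}(\delta-i\lambda)^s,$$
with principal powers. This is a combination of two Hurwitz zeta functions. So $(s+1)T_\omega$ extends holomorphically to all $s$, jointly with $\delta$. The Lipschitz summation formula says that
$$\sum_{k\ge1}\omega^ke^{-k\delta}k^{-s-1}=\Gamma(-s)\big(\mathbf 1_{\omega=1}\,\delta^s+T_\omega(\delta,s)\big)$$
for $\Re\delta>0$ and $\Re s<-1$. By continuation in $s$ and then continuity in $\delta$, it also holds for $\Re\delta\ge0$, $\Re s>0$, $s\notin\mathbb Z$. For such $s$ and $0\le x\le\varrho$ we therefore have
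$$\sum_kB_k(x)k^{-s-1}=\Gamma(-s)\big(S(x,s)+U(x,s)\big),$$
where
$$S(x,s)=\sum_{\omega_j=1}\varepsilon_j\delta_j(x)^s,\qquad U(x,s)=\sum_{j\in J}\varepsilon_j\big(T_{\omega_j}(\delta_j(x),s)-T_{\omega_j}(0,s)\big)=\sum_{n\ge1}U_n(s)x^n.$$
If $\Re s>n_1$, then $S(x,s)=O(x^{n_1})$. Comparison with (3.4) shows that $\sum_kb_n(k)k^{-s-1}=\Gamma(-s)U_n(s)$ for $n<n_1$. So (3.5) becomes
$$\mathcal HF(s)=A(s)+\Gamma(-s)\sum_{1\le n<n_1}U_n(s)\Pi(n/N,s)+E(s), \tag{3.6}$$
where
$$A(s)=\sum_{q>q_0}(\log q)^{-s}S(x_q,s),\qquad E(s)=\sum_{q>q_0}(\log q)^{-s}\sum_{n\ge n_1}U_n(s)x_q^n.$$
The series for $(s+1)E(s)$ converges locally uniformly on $\mathbb C$. Thus (3.6) shows that *$A$ continues meromorphically to $\mathbb C$*.

### 3.2. No $\omega_j$ equals $1$

Suppose that some $\omega_j=1$. We show that $A$ has a branch point.

By (2.5), in which $\Re\gamma_j\ge0$, we can expand
$$S(x_q,s)=\sum_y\sum_{n\ge0}f_{y,n}(s)\,q^{-ys-n/N}.$$
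Here $y$ runs over the finitely many values $\kappa_j$ with $\omega_j=1$, and the $f_{y,n}$ are entire.

Call $(y,n)$ *active* if $f_{y,n}\not\equiv0$. Active pairs exist. Indeed, for small $x>0$ the numbers $\delta_j(x)$ with $\omega_j=1$ are distinct and nonzero, so their $s$th powers are linearly independent functions of $s$.

Let $s_*$ be the maximum of $-n/(Ny)$ over active pairs, and call the active pairs attaining it *extremal*. Choose $n_2$ with $ys_*+n_2/N>1$ for all $y$. By (3.2), for large $\Re s$,
$$A(s)=\Gamma(-s)\sum_{(y,n)\text{ active},\ n<n_2}f_{y,n}(s)\,\Pi(ys+n/N,s)+A_1(s), \tag{3.7}$$
where $A_1$ is holomorphic in $\Re s>s_*$.

Let $(y_0,n_0)$ be the extremal pair with least $y$. For a large prime $\ell$ put $s_\ell=s_*+1/(y_0\ell)$. Consider the positive numbers $w_{y,n}=ys_\ell+n/N$ arising in (3.7).

* For an extremal pair, $w_{y,n}=(y/y_0)/\ell$. By Lemma 1 this is a pole of $D$ exactly when $(y,n)=(y_0,n_0)$.
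* For any other pair, $w_{y,n}$ decreases strictly to a positive limit as $\ell\to\infty$. So it is not a pole for large $\ell$.

Fix such an $\ell$, and choose $w_1>0$ smaller than all these $w_{y,n}$. Formula (3.7) holds for every small $\eta$. In it, take $\eta$ so small that $D$ has no pole in the sector $0<\arg(w-w_1)<2\eta$. Then $\Pi(w,s)$ is jointly holomorphic for $w$ in this sector and $s\in\mathbb C$. So (3.7) persists throughout $0<\arg(s-s_\ell)<2\eta$.

Apply (3.3) with a small fixed $\rho$. Its integral term is holomorphic in a full neighbourhood of $(w_{y,n},s_\ell)$. Hence, for $s$ near $s_\ell$ in the sector,
$$A(s)=r(1/\ell)\,\Gamma(-s)f_{y_0,n_0}(s)\,y_0^s\,(s-s_\ell)^s+(\text{a function meromorphic at }s_\ell).$$
So $(s-s_\ell)^s$ is meromorphic at $s_\ell$. This is false, because its logarithmic derivative is $\log(s-s_\ell)+s/(s-s_\ell)$.

Therefore no $\omega_j$ equals $1$, and $A=0$.

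### 3.3. Asymptotics as $s\to-\infty$

For $\lambda\in\frac{2\pi}M\mathbb Z\setminus\{0\}$ define polynomials $h_{n,\lambda}$ by
$$\sum_{n\ge1}h_{n,\lambda}(s)x^n=\sum_{j:\ \omega_j=e^{i\lambda}}\varepsilon_j\Big(\big(1+i\delta_j(x)/\lambda\big)^s-1\Big).$$
For real $s\le-2$ we have
$$U_n(s)=\sum_\lambda h_{n,\lambda}(s)(-i\lambda)^s,\qquad h_{n,\lambda}(s)\ll_n|s|^n\ \text{ uniformly in }\lambda. \tag{3.8}$$

Now call $(n,\lambda)$ *active* if $h_{n,\lambda}\ne0$. Active pairs exist, by linear independence as in §3.2. Let $V_0>0$ be the minimum of $|\lambda|n/N$ over active pairs. Call the finitely many active pairs attaining it *extremal*. There is a $V_1>V_0$ such that all other active pairs satisfy $|\lambda|n/N\ge V_1$.

Choose $n_1$ so large that $b=n_1/N-2$ satisfies $\pi b/M>V_0$. Then every extremal pair has $n<n_1$.

On $|x|\le\varrho$ we have $|\delta_j(x)-i\lambda|\ge|\lambda|/2$, so $U(x,s)\ll(\pi/M)^s$ for $s\le-2$. Cauchy's estimate and the inequality $y^{-s}e^{-by}\le\Gamma(1-s)b^s$ for $y>0$ give
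$$E(s)\ll(\pi/M)^s\sum_{q>q_0}(\log q)^{-s}q^{-b-2}\ll\Gamma(1-s)(\pi b/M)^s.$$
By (3.1), $\mathcal HF(s)$ grows at most exponentially as $s\to-\infty$. Dividing (3.6) by $\Gamma(-s)$, we obtain
$$\sum_{1\le n<n_1}U_n(s)\Pi(n/N,s)=O(V_0^s)\qquad(s\to-\infty). \tag{3.9}$$

Let $0<V<V_0$. For each $n<n_1$ apply (3.3) at $w=n/N$, with a radius $\rho_n$ strictly between $(V/V_0)n/N$ and $n/N$. Then $|\lambda|\rho_n>V$ for every active $(n,\lambda)$. By (3.8), the integral terms contribute $O(V^s)$ to (3.9). So do the residue terms at poles $w$ with $|\lambda(n/N-w)|>V$. Hence
$$\sum r(w)\,h_{n,\lambda}(s)\,(-i\lambda)^s(n/N-w)^s=O(V^s)\qquad(s\to-\infty). \tag{3.10}$$
This finite sum runs over active $(n,\lambda)$ with $n<n_1$ and poles $w$ of $D$ with $0<|\lambda(n/N-w)|\le V$.

Collect terms to write the left side of (3.10) as $\sum_\tau P_\tau(s)e^{\tau s}$, with distinct $\tau\in\mathbb C$ and polynomials $P_\tau$. A triple $(n,\lambda,w)$ contributes to a $\tau$ with $e^\tau=-i\lambda(n/N-w)$. The bound forces
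$$P_\tau=0\quad\text{whenever }|e^\tau|<V. \tag{3.11}$$
Otherwise, dividing by the dominant factor $s^de^{s\Re\tau}$ would give a nonzero finite sum $\sum c_te^{its}$, with real frequencies $t$, that tends to $0$. This is impossible, since such a sum has positive mean square.

Let $(n_0,\lambda_0)$ be an extremal pair with $|\lambda_0|$ maximal. For a large prime $\ell$ put $v_\ell=\lambda_0(n_0/N-1/\ell)$, so that $0<|v_\ell|<V_0$. We claim that $(n_0,\lambda_0,1/\ell)$ is the only triple with $\lambda(n/N-w)=v_\ell$.

* If $(n,\lambda)$ is not extremal, then $w$ lies in the compact disc $|w-n/N|\le(V_0/V_1)n/N$ inside $\Re w>0$. So there are only finitely many such triples with $0<|\lambda(n/N-w)|\le V_0$. For large $\ell$ none of them gives $v_\ell$.
* If $(n,\lambda)$ is extremal and $\lambda\lambda_0<0$, then $w=2n/N-|\lambda_0/\lambda|/\ell$. This is not a pole for large $\ell$, because poles are isolated.
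* If $(n,\lambda)$ is extremal and $\lambda\lambda_0>0$, then $w=(\lambda_0/\lambda)/\ell$. Lemma 1 forces $\lambda=\lambda_0$, and hence $n=n_0$.

This proves the claim. Take $V\in(|v_\ell|,V_0)$. The exponent $\tau$ of our triple has $|e^\tau|<V$ and $P_\tau=r(1/\ell)h_{n_0,\lambda_0}\ne0$. This contradicts (3.11) and proves Theorem A for non-expanding $W$. ∎

## 4. Proof of Theorem B(i) and (ii)

We use the six exponentials theorem [L, Ch. II]. It states that if $x_1,x_2$ are linearly independent over $\mathbb Q$, and so are $y_1,y_2,y_3$, then some $e^{x_ay_b}$ is transcendental.

**Lemma 4.** *There is a $\sigma_0>0$ with the following property. Let $z$ be a non-real zero or pole of $W_{\mathfrak p}$, where $\mathfrak p\mid p$, with $0<\Re z<\sigma_0$. Then no $W_{\mathfrak p'}$ with $\mathfrak p'\nmid p$ has a zero or pole in $\mathbb Q_{>0}z$. Moreover, $\mathbb Q_{>0}z$ contains only $O(1)$ zeros and poles of Euler factors, uniformly in $z$.*

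*Proof.* The number $q^z$ is algebraic of bounded degree, and hence so is $q^{2\Re z}=|q^z|^2$. If $\Re z$ is rational, Eisenstein's criterion therefore bounds its denominator. So $\Re z$ is irrational if $\sigma_0$ is small enough. Then $1,z,\bar z$ are linearly independent over $\mathbb Q$.

A zero or pole in $\mathbb Q_{>0}z$ belonging to a rational prime $p'\ne p$ would make all of $p,p^z,p^{\bar z},p',p'^z,p'^{\bar z}$ algebraic. This contradicts the six exponentials theorem.

Finally, the zeros and poles of the factors above $p$ lie on boundedly many vertical lines, and each of these meets $\mathbb R_{>0}z$ at most once. ∎

Suppose that $\Re z=0$ is not a natural boundary. By conjugation symmetry, $Z$ is then holomorphic and nonzero on some disc $\mathcal D$ with centre $it_0$, $t_0>0$, and radius $r_0<\min(\sigma_0,t_0)$. Put $\mathcal D^+=\mathcal D\cap\{\Re z>0\}$. We show that $W$ is non-expanding and that $\theta\ge1/2$.

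If $W$ is expanding, choose $j$ with $|\alpha_j(x)|>1$ for small $x>0$. For each large prime $p$ that splits completely in $K$, the equation $p^z=\alpha_j(x_p)$ has a solution $z_p\in\mathcal D^+$. By Lemma 4,
$$\text{the } z_p\text{ are distinct, and }\operatorname{loc}(z_p)=[K:\mathbb Q]\,\varepsilon_j\ne0. \tag{4.1}$$

If some $|\omega_j|>1$, we use this $j$ and Estermann's count. There are $\gg P/\log P$ points $z_p$ with $p\le P$, and they satisfy $\Re z_p\gg1/\log P$. In this part of $\mathcal D^+$ only $k\ll\log P$ contribute to the double sum in (2.4). That sum is therefore nonzero at only $O(\log^3P)$ points there. This contradicts $\operatorname{ord}Z=0$ on $\mathcal D^+$. Hence all $|\omega_j|\le1$, and (2.5) applies.

### 4.1. Regrouping the zeta factors

The ghost is cyclotomic, so $c_0(k)=0$ for large $k$. For $k>n\ge1$, only $j\in J$ contribute to $a_n(k)$. By (2.5), $a_n(k)/k$ is then a quasi-polynomial in $k$ of degree less than $n$. By (2.3), $c_n(k)$ also agrees for $k>n$ with such a quasi-polynomial $\tilde c_n(k)$. Let $M_1$ be a common period for $1\le n<N$.

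Let $\mathcal V$ be the span of the functions $k^e\chi(k)$, where $0\le e<N$ and $\chi$ is a *primitive* Dirichlet character of conductor dividing $M_1$. We need two properties of $\mathcal V$.

First, every nonzero $v\in\mathcal V$ restricts to a nonzero polynomial of degree less than $N$ on some reduced residue class modulo $M_1$. This follows from the linear independence of characters.

Second, we can write
$$\tilde c_n(k)=\sum_{d\mid(k,M_1)}v_{n,d}(k/d),\qquad v_{n,d}\in\mathcal V,$$
with $v_{n,d}=0$ whenever $\tilde c_n=0$. To see this, express the indicator of a class $a\bmod M_1$ through the functions $\mathbf 1_{g\mid k}\,\chi(k/g)$, where $g=(a,M_1)$ and $\chi$ is a character modulo $M_1/g$. Then pass to the primitive character $\chi^*$ inducing $\chi$, using
$$\chi(k)=\sum_{e\mid(k,M_1/g)}\mu(e)\chi^*(e)\chi^*(k/e).$$

For $\Re w>0$ define
$$v_w=\sum_{n=1}^{N-1}\sum_{d\mid M_1}\nu(n/N+dw)\,v_{n,d}\in\mathcal V,\qquad\Sigma=\{w:\Re w>0,\ v_w\ne0\}.$$
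The set $\Sigma$ is stable under conjugation and lies in $0<\Re w<1$. It has $O(T\log T)$ points of modulus at most $T$, for $T\geq 2$.

The double sum in (2.4) differs from
$$m(z)=\sum_{k\ge1}v_{kz}(k)$$
by a finite linear combination of functions $\nu(n/N+kz)$. Hence
$$m(z)=\operatorname{loc}(z)\quad\text{for all but finitely many }z\in\mathcal D^+. \tag{4.2}$$
By Lemma 4, each set $\mathbb Q_{>0}w\cap\mathcal D^+$ contains only $O(1)$ points with $m\ne0$, uniformly in $w$.

### 4.2. The set $\Sigma$ is finite

We adapt the two-step count of [BS1, Lemma 1]. Call $w\in\Sigma$ *maximal* if $jw\notin\Sigma$ for all integers $j\ge2$. Let $w$ be maximal, with $\Im w$ large and positive. Let $I$ be either $(t_0-r_0/2,t_0)$ or $(t_0,t_0+r_0/2)$.

The prime number theorem in progressions gives $\gg|w|/\log|w|$ primes $\ell$ with $|w|/\ell\in I$ and $v_w(\ell)\ne0$. For these, $w/\ell\in\mathcal D^+$. After discarding $O(1)$ of them, we also have $m(w/\ell)=0$ and $w/\ell\notin\Sigma$.

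The term $k=\ell$ of $m(w/\ell)$ is nonzero, so $kw/\ell\in\Sigma$ for some $k\ne\ell$. Take the largest such $k$, and call $kw/\ell$ a *child* of $w$. We have $k>1$, and $\ell\nmid k$ because $w$ is maximal. The child is again maximal, since no multiple of $k$ equals $\ell$.

Suppose that $\Sigma$ is infinite. Choose $w_0\in\Sigma$ in the upper half-plane, of largest modulus on its ray, with $T=|w_0|$ large. Using the lower interval $I$, we get $\gg T/\log T$ distinct children $w'=kw_0/\ell$, with $k<\ell$ and $\ell>T/t_0$. All but $O(T^{2/3}\log T)$ of them satisfy $|w'|\ge T^{2/3}$.

For each of these, use the upper interval $I$. This gives $\gg T^{2/3}/\log T$ children $w''=k'w'/\ell'$ with $\ell'\nmid k$. Since $|w''|\le T$, we have $k'<T/t_0<\ell$. Hence the fraction $w''/w_0=kk'/(\ell\ell')$ is in lowest terms, and $w''$ determines the set $\{\ell,\ell'\}$.

We have found $\gg T^{5/3}/\log^2T$ points of $\Sigma$ of modulus at most $T$. This is a contradiction, so $\Sigma$ is finite.

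It follows that $m$ has finite support in $\mathcal D^+$. By (4.1) and (4.2), $W$ is non-expanding. This proves (i).

### 4.3. The inequality $\theta\ge1/2$

Suppose that $\theta<1/2$. Then $n_0=N\theta$ is the least $n\ge1$ with $\tilde c_n\ne0$. Choose $d_0,k_0$ with $v_{n_0,d_0}(k_0)\ne0$, and put
$$G(w)=\sum_{n=n_0}^{N-1}\sum_{d\mid M_1}d\,v_{n,d}(k_0)\,\frac{\zeta_K'}{\zeta_K}(n/N+dw)=\sum_{j\ge2}g(j)j^{-w}.$$
We have $g(j)\ll\log j$. For large completely split primes $p$, the term $(n_0,d_0)$ dominates $g(p^{d_0})$. Thus
$$|g(p^{d_0})|\gg p^{-\theta}\log p. \tag{4.3}$$

The residue of $G$ at $w$ is $v_w(k_0)$, so $G$ has only finitely many poles in $\Re w>0$. Fix a small $\sigma>0$. By (2.1), for $\sigma/2\le\Re w\le3$ and large $|\Im w|$, the function $G(w)$ equals the sum of its polar parts at the poles $w'$ with $|\Im(w'-w)|\le1$, up to $O(\log|\Im w|)$. These poles have $\Re w'\le0$. Hence $G(w)\ll\log|\Im w|$ in this range.

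Let $T\le t\le2T$. Shift the contour to $\Re w=-\sigma/2$ in
$$\sum_jg(j)j^{-\sigma-it}e^{-j/\sqrt T}=\frac1{2\pi i}\int_{(2)}G(\sigma+it+w)\Gamma(w)T^{w/2}\,dw.$$
The finitely many poles of $G$ contribute exponentially small amounts, so the sum is $O(\log T)$. The mean value theorem
$$\int_T^{2T}\Big|\sum_j a_jj^{-it}\Big|^2dt=\sum_j|a_j|^2(T+O(j))$$
now gives
$$\sum_{j\le\sqrt T}|g(j)|^2j^{-2\sigma}\ll\log^2T.$$
If $2\theta+2\sigma d_0<1$, then (4.3) makes the left side at least a positive power of $T$. This contradiction proves (ii). ∎

## 5. Proof of Theorem B(iii)

We first need an estimate of Vinogradov's type that is uniform for exponents near $0$ and $1$. Write $e(t)=e^{2\pi it}$.

**Lemma 5.** *Fix $A,C>0$. Let $y$ be large, and let $c,m$ be real numbers with*
$$0<c\le\tfrac32,\qquad\min(c,|c-1|)\ge(\log y)^{-C},\qquad\exp\big((\log y)^{1/4}\big)\le|m|y^c\le y^C.$$
*Then $\sum_{y<p\le y'}e(mp^c)\log p\ll y(\log y)^{-A}$, uniformly for $y'\le2y$.*

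*Proof.* Write $\lessapprox$ for $\ll$ up to a fixed power of $\log y$. We use van der Corput's estimate [T, Theorems 5.9, 5.11, 5.13]. If $k\ge2$ and $|f^{(k)}|\asymp\Lambda$ on an interval of length at most $H$, where $H\geq 1$, then with $R=2^{k-1}$,
$$\sum e(f(n))\ll H\Lambda^{1/(2R-2)}+H^{1-2/R}\Lambda^{-1/(2R-2)}.$$

Apply this to $f(n)=hn^c$ on a subinterval of $[H,2H]$, where $H\ge y^{1/3}$ and $0<\Theta=|h|H^c\le y^{C+1}$. Up to powers of $\log y$, we have $\Lambda=\Theta H^{-k}$. If $\Theta\le H^{3/2}$, take $k=2$. Otherwise take the bounded integer $k\ge3$ with $H^{-3/2}<\Theta H^{-k}\le H^{-1/2}$. In either case, for some $\epsilon=\epsilon(C)>0$,
$$\sum e(hn^c)\lessapprox H(H^{-\epsilon}+\Theta^{-1/2}). \tag{5.1}$$

Higher prime powers contribute negligibly to the sum in the lemma. Apply Vaughan's identity [IK, §13.4] with both parameters equal to $U=\exp((\log y)^{1/5})$. The Type I sums have outer variable at most $U^2$. By (5.1) and partial summation they are $\lessapprox y(y^{-\epsilon/2}+(|m|y^c)^{-1/2})$.

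There are $O(\log y)$ Type II sums, of the form
$$S=\sum_{d\sim H',\ n\sim H,\ y<dn\le y'}a_db_n\,e(m(dn)^c).$$
Here $HH'\asymp y$, the coefficients have mean square $\lessapprox1$, and by symmetry $H\ge H'\gg U$. Cauchy's inequality gives
$$|S|^2\lessapprox H\sum_{d_1}|a_{d_1}|^2\sum_{d_2}\Big|\sum_ne\big(m(d_1^c-d_2^c)n^c\big)\Big|,$$
where $n$ runs over an interval depending on $d_1,d_2$. For $d_1\ne d_2$ use (5.1), with $\Theta\asymp c|m|y^c|d_1-d_2|/H'$. This gives
$$|S|^2\lessapprox y^2\big(U^{-1}+y^{-\epsilon/2}+(|m|y^c)^{-1/2}\big),$$
which suffices. ∎

Now let $K=\mathbb Q$, let $W$ be a polynomial, and let $\kappa\ge1$. By (i) we may assume that $W$ is non-expanding. Since $B_k(x_p)\ll k/p$, the series (2.6) converges absolutely in $\Re z>0$, and $F(z)\ll(\Re z)^{-2}$ there.

Suppose that $\Re z=0$ is not a natural boundary. By Lemma 3 and conjugation symmetry, $F$ is holomorphic near some $it_0$ with $t_0>0$.

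Let $\omega=\omega_j$ for some $j\in J$ with $\kappa_j=\kappa$, and put
$$\Omega(t)=\sum_{j:\ \omega_j=\omega,\ \kappa_j=\kappa}\varepsilon_j\big(e^{-2\pi\gamma_j/t}-1\big).$$
This is an exponential polynomial in $1/t$. Its constant term is nonzero, because all $\varepsilon_j>0$. After moving $t_0$ slightly we may assume that $\Omega(t_0)\ne0$.

### 5.1. The test function

Let $\lambda_0\to+\infty$ through solutions of $e^{i\lambda_0}=\omega$. Put
$$L=\lambda_0/t_0,\qquad Q=e^L,\qquad m=\lceil Q^{\kappa-1}\rceil,\qquad\varphi(t)=-2\pi m\,e^{\lambda_0/t},$$
$$T=\varphi'(t_0)\sim2\pi Q^\kappa L/t_0,\qquad T_1=TL^{-4\kappa},\qquad\Delta=L^{-4\kappa-2}.$$
Below, $A$ denotes an arbitrarily large constant.

Fix a nonzero $\psi\in C_c^\infty(-1,1)$ with $\psi\ge0$. Set
$$\psi_0(t)=\psi\big((t-t_0)/\Delta\big),\qquad g(t)=\psi_0(t)e^{i\varphi(t)-iTt}.$$
On the support of $g$ we have $\varphi'-T\ll TL\Delta=T_1/L$, and $\varphi^{(k)}\ll TL^{k-1}$ for $k\geq 2$. Hence $g^{(k)}\ll_k(T_1/L)^k$.

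Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and define entire functions
$$\Psi(z)=\frac1{2\pi}\int\chi(v)e^{vz}dv,\qquad G(z)=T_1\int g(t)\Psi\big(T_1(z-it)\big)dt,\qquad\Phi(z)=e^{Tz}G(z).$$
The function $t\mapsto\Psi(it)$ has integral $1$, and its higher moments vanish. So Taylor's theorem gives
$$G(it)=g(t)+O(L^{-A}). \tag{5.2}$$
Integration by parts in $\Psi$ gives
$$|G(z)|+T_1^{-1}|G'(z)|\ll e^{T_1|\Re z|}\big(1+T_1\max(0,|\Im z-t_0|-\Delta)\big)^{-A}. \tag{5.3}$$
Also $\Phi(z)=\int h(v)e^{vz}dv$ for a smooth $h$ supported in $[T-T_1,T+T_1]$.

Consider
$$\mathcal I=\frac1{2\pi i}\int_{\Re z=1/T}F(z)\Phi(z)\,dz.$$
Push the contour to the left edge of a fixed small square about $it_0$ on which $F$ is holomorphic. On that edge, $e^{Tz}$ makes $\Phi$ exponentially small. On the rest of the contour $\Im z$ stays away from $t_0$, and (5.3) gives rapid decay. Hence
$$\mathcal I=O(1). \tag{5.4}$$

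On the other hand, Fourier inversion gives $\mathcal I=\sum_{p>q_0}\log p\sum_kB_k(x_p)h(k\log p)$. Poisson summation in $k$ turns this into
$$\mathcal I=\sum_{q_0<p\le e^{2T}}\ \sum_{j\in J}\varepsilon_j\sum_{\lambda:\ e^{i\lambda}=\omega_j}\big(\Phi(it+\xi_j)-\Phi(it)\big), \tag{5.5}$$
where we abbreviate
$$t=\frac\lambda{\log p},\qquad\xi_j=\xi_j(p)=-\frac{\delta_j(x_p)}{\log p}.$$
Note that $\Re\xi_j\le0$ and $\xi_j\ll p^{-\kappa}/\log p$. We shall show that $|\mathcal I|\gg Q\Delta$, contradicting (5.4).

### 5.2. Reduction to exponential sums

We use the prime number theorem in the form
$$\sum_{p\le y}1/p=\log\log y+\text{const}+O\big(e^{-c_0\sqrt{\log y}}\big),\qquad c_0>0. \tag{5.6}$$

Put $Q_1=Q\Delta/L$. By (5.3), each prime contributes $O(\log p)$ to (5.5). So the primes $p\le Q_1$ contribute $O(Q_1)=o(Q\Delta)$.

For $p>Q_1$ we have $\xi_j=o(\Delta)$. A term with $|t-t_0|>2\Delta$ is then $\ll T|\xi_j|(T_1|t-t_0|)^{-A}$. These terms total $O(1)$.

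Call the remaining pairs $(p,\lambda)$ *central*. They satisfy $\log p\asymp\lambda$ and $L\ll\lambda\ll T$. For fixed $\lambda$, (5.6) shows that $\sum1/p\ll\Delta$ over central pairs. Therefore
$$\sum_{\rm central}\frac1{p\log p}\ll\Delta L.$$
For $1\le Y\le T$ we have $\min(1,Y|\xi_j|)\ll Y^{1/\kappa}L/(p\log p)$, as one sees by treating $p\le Y^{1/\kappa}$ and $p>Y^{1/\kappa}$ separately. Thus
$$\sum_{\rm central}\min(1,Y|\xi_j|)\ll Y^{1/\kappa}\Delta L^2. \tag{5.7}$$

By (5.2), (5.3) and $\Re\xi_j\le0$,
$$\begin{aligned}\Phi(it+\xi_j)-\Phi(it)&=e^{iTt}\Big((e^{T\xi_j}-1)G(it)+e^{T\xi_j}\big(G(it+\xi_j)-G(it)\big)\Big)\\&=(e^{T\xi_j}-1)\psi_0(t)e^{i\varphi(t)}+O\big(L^{-A}\min(1,T|\xi_j|)+\min(1,T_1|\xi_j|)\big).\end{aligned}$$
We have $T^{1/\kappa}\ll QL$ and $T_1^{1/\kappa}\ll QL^{-3}$. So (5.7) bounds the total error by $O(Q\Delta/L)$. Since $e^{i\varphi(t)}=e(-mp^{\lambda_0/\lambda})$, we obtain
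$$\mathcal I=\sum_{\lambda\in\frac{2\pi}M\mathbb Z_{>0}}S_\lambda+o(Q\Delta), \tag{5.8}$$
where
$$S_\lambda=\sum_{Q_1<p\le e^{2T}}w_\lambda(p)\,\psi_0\Big(\frac\lambda{\log p}\Big)\,e\big(-mp^{\lambda_0/\lambda}\big),\qquad w_\lambda(p)=\sum_{j:\ \omega_j=e^{i\lambda}}\varepsilon_j\big(e^{T\xi_j(p)}-1\big).$$

### 5.3. The three ranges

**The term $\lambda=\lambda_0$.** Here $e(-mp)=1$, because $mp$ is an integer. On the support of $\psi_0$ we have $p\sim Q$. So $T\xi_j(p)$ tends uniformly to $-2\pi\gamma_j/t_0$ if $\kappa_j=\kappa$, and to $0$ otherwise. Thus $w_{\lambda_0}(p)\to\Omega(t_0)\ne0$.

The weight $\psi_0(\lambda_0/\log p)$ is nonnegative, and is bounded below on an interval of length $\asymp QL\Delta$ near $Q$. By (5.6) this interval contains $\gg Q\Delta$ primes. Hence
$$|S_{\lambda_0}|\gg Q\Delta.$$

**The terms $\lambda\ne\lambda_0$ with $\lambda\le L^3$.** Since $\lambda\Delta=o(1)$, the primes in a nonempty sum $S_\lambda$ lie in a single interval $(y,2y]$, with $y\gg Q_1$ and $L\ll\log y\ll L^3$. The exponent $c=\lambda_0/\lambda$ satisfies
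$$L^{-2}\ll c\le1+o(1),\qquad|c-1|\gg L^{-3},\qquad my^c\asymp Q^\kappa.$$
So Lemma 5 applies. As a function of a real variable $p\in[y,2y]$, the weight $w_\lambda(p)\psi_0(\lambda/\log p)/\log p$ has supremum and total variation $O(Ty^{-\kappa})$. Partial summation gives
$$S_\lambda\ll Ty^{1-\kappa}L^{-A}\ll TQ_1^{1-\kappa}L^{-A}\ll QL^{O(1)-A}.$$
These $O(L^3)$ terms therefore total $o(Q\Delta)$.

**The terms $\lambda>L^3$.** Now $\log p\gg L^3$. Since $\kappa\ge1$, there are bounded constants $C_\lambda$ with
$$w_\lambda(p)=\frac{C_\lambda T}{p\log p}+O\big(T^2p^{-1-1/N}\big).$$
Each $p$ occurs for $O(\log p)$ values of $\lambda$, so the error terms total $O(1)$. By (5.6) and partial summation, the main term of $S_\lambda$ is
$$\frac{C_\lambda T}\lambda\sum_p\frac tp\,\psi_0(t)e^{i\varphi(t)}=\frac{C_\lambda T}\lambda\Big(\int_{I_\lambda}\psi_0(t)e^{i\varphi(t)}dt+O\big(Te^{-c_1\sqrt\lambda}\big)\Big)$$
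for some interval $I_\lambda$ and a constant $c_1>0$. On the support of $\psi_0$, the derivative $\varphi'\asymp T$ is monotone. Integration by parts shows that the integral is $O(1/T)$. The error term is also $O(1/T)$, because $\lambda>L^3$ and $\log T\ll L$. These terms therefore total $O(1+\sum_{\lambda\ll T}1/\lambda)=O(L)$.

By (5.8), $|\mathcal I|\gg Q\Delta\to\infty$. This contradicts (5.4) and completes the proof of Theorem B. ∎

## 6. Proofs of the corollaries

*Proof of Corollary C.* By Theorem B(i) we may assume that $W$ is non-expanding. Since the ghost is squarefree, the $\omega_j$ with $j\in J$ are distinct, and $\varepsilon_j=1$ for these $j$. By (2.3) and (2.5), for $k>n$,
$$c_n(k)=0\quad(1\le n<N\kappa),\qquad c_n(k)=-\sum_{j:\ \kappa_j=\kappa}\gamma_j\omega_j^k\quad(n=N\kappa).$$
The last expression is periodic in $k$ and not identically zero. Also $c_0(k)=0$ for large $k$. Hence $\theta=\kappa$, and Theorem B(ii) and (iii) give the first assertion. If $\beta\in\mathbb Z$, then $\theta\in\mathbb Z$, which gives the second. ∎

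*Proof of Corollary D.* By [CSV, Theorem 1.2 and §4.1], the zeta function is a finite product of Dedekind zeta factors and their inverses, times $\prod_{\mathfrak p}V_n(q,q^{-s})$, where
$$V_n(X,Y)=\sum_{w\in S_n}X^{-\ell(w)}\prod_{j\in\operatorname{Des}(w)}X^{n^2-j^2-1}Y^{n-j}.$$
Here $\ell(w)$ is the Coxeter length. Put $x=X^{-1}$ and $u=X^{2n-3}Y$, and conjugate $w$ by the longest element. This gives
$$V_n=\sum_{w\in S_n}x^{\ell(w)-|\operatorname{Des}(w)|}\prod_{i\in\operatorname{Des}(w)}x^{(i-1)(i-2)}u^i.$$
All exponents of $x$ are nonnegative. Modulo $x^2$, only descent sets contained in $\{1,2\}$ contribute. For $n\ge4$, the length generating functions of the descent classes $\{1\}$, $\{2\}$ and $\{1,2\}$ are respectively
$$x+x^2+O(x^3),\qquad x+2x^2+O(x^3),\qquad x^3+O(x^4).$$
Therefore
$$V_n\equiv1+(1+x)u+(1+2x)u^2+xu^3\equiv(1+xu)\big(1+u+(1+x)u^2\big)\pmod{x^2}.$$
The roots of $1+u+u^2$ are simple. So $V_n$ has a reciprocal root $\alpha(x)$ with $|\alpha(x)|^2=1+x+O(x^2)$ for real $x$.

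This root is nonconstant and $\alpha(0)\neq 0$, so it does not belong to a cyclotomic factor. Hence the reduced part of $V_n$ has $\beta=2n-3$ and is expanding. Theorem B(i) applies. ∎
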